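\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ty}{\mathsf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
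\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\PGSO}{PGSO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tran}{Tran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Global $A$-packets for $\ty F_4$]{Global $A$-packets of type $\ty A_2+\wt{\ty A}_1$ for $\ty F_4$:\\ the non-dihedral case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cuspidal representation $\tau$ of $\PGL_2$ over a number field defines an $A$-parameter for $\ty F_4$ with unipotent part $\ty A_2+\wt{\ty A}_1$, the counterpart of a long root parameter for $\ty G_2$. For every non-dihedral $\tau$, we construct the local packets, prove Arthur's multiplicity formula, and show that the global packet exhausts its near equivalence class. There is no hypothesis on ramification or on central $L$-values. We compute the stable trace formula of $\ty F_4$ at this parameter from the twisted trace formula of $\ty E_6$, in which cusp forms are ruled out by an Eisenstein series on $\ty E_8$.
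\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Arthur's conjectures \cite{A89} partition the discrete spectrum of a reductive group into $A$-packets and predict the multiplicity of each member. For quasi-split classical groups they are proved by comparison with $\GL_N$ \cite{A13,Mok}. Among exceptional groups, the best understood is $\ty G_2$. Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS} proved the multiplicity formula for its long root packets when the underlying form on $\PGL_2$ is dihedral, has nonzero central $L$-value, and satisfies some local conditions. More recently, Takanashi \cite{Tak} constructed all non-tempered $p$-adic packets of $\ty G_2$, and Gan--Shin--Takanashi \cite{GST} transferred its discrete spectrum to $\GL_8$ by triality.

This paper concerns the next group, $\ty F_4$, for which no transfer to a general linear group is available. Halawi \cite{Hal} studied residues of degenerate Eisenstein series on the split form. For the definite form over $\Q$, Shan \cite{Sha24} worked out what Arthur's conjectures predict in level one, and he studied one family by an exceptional theta lift \cite{Sha25}.

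Let $G$ be the split group of type $\ty F_4$ over a number field $F$. The long root orbit of $\ty G_2$ is the smallest orbit in the special piece of $\ty G_2(a_1)$, whose component group is $S_3$. In $\wh G$, the same position under the orbit $\ty F_4(a_3)$, whose component group is $S_4$, is occupied by $\ty A_2+\wt{\ty A}_1$. Its reductive centralizer is again $\SL_2$, and we get a homomorphism
\[
\psi:\SL_2(\C)\times\SL_2(\C)\to\Spin_9(\C)\subseteq\wh G
\]
lifting $\Sym^2\boxtimes\Sym^2$. So a cuspidal automorphic representation $\tau$ of $\PGL_2(\A_F)$ defines an $A$-parameter for $G$. On the $26$-dimensional representation, it is
\[
\Sym^3\tau[2]\boxplus\Sym^2\tau[3]\boxplus\tau[4]\boxplus[1].
\]
If $\tau_v$ has Satake parameter $\diag(t_v,t_v^{-1})$, put
\[
c_v=\psi\big(\diag(t_v,t_v^{-1}),\diag(q_v^{1/2},q_v^{-1/2})\big).
\]
Let $\cA_\tau(G)$ be the sum of all irreducible subrepresentations of the discrete spectrum of $G$ with Satake parameter $c_v$ for almost all $v$. Let $\pi_v^0$ be the Langlands quotient attached to the local $A$-parameter (see \S\ref{ss:standard}), and set
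\[
\epsilon_\tau=\epsilon(\tfrac12,\tau)\,\epsilon(\tfrac12,\Sym^3\tau).
\]
For each place $v$, we construct two semisimple representations $\pi_v^+$ and $\pi_v^-$ of $G(F_v)$ of finite length, depending only on $\tau_v$. Our main result is the multiplicity formula for them.

\begin{thmx}[\S\ref{ss:AMF}]\label{thmA}
Let $F$ be any number field, and let $\tau$ be any non-dihedral cuspidal automorphic representation of $\PGL_2(\A_F)$. Then
\[
\cA_\tau(G)\cong\bigoplus_{(\epsilon_v)_v}\ \bigotimes_v{}'\,\pi_v^{\epsilon_v},
\]
where $(\epsilon_v)_v$ ranges over the families of signs such that
\begin{itemize}
\item $\epsilon_v=+1$ unless $\tau_v$ is a discrete series,
\item $\prod_v\epsilon_v=\epsilon_\tau$.
\end{itemize}
The residual part of $\cA_\tau(G)$ is $\bigotimes'_v\pi^0_v$ if $L(\frac12,\tau)L(\frac12,\Sym^3\tau)\neq0$, and it is zero otherwise.
\end{thmx}

The local packets have the following properties.

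\begin{thmx}[\S\ref{ss:local}]\label{thmB}
Let $\tau$ be as in Theorem \ref{thmA}.
\begin{enumerate}
\item The character of $\pi_v^+-\pi_v^-$ is stable, and that of $\pi_v^++\pi_v^-$ is the endoscopic transfer of the corresponding packet of $\PGSp_8(F_v)$.
\item The representation $\pi^0_v$ occurs once in $\pi_v^+$ and does not occur in $\pi_v^-$.
\item If $\tau_v$ is not a discrete series, then $\pi_v^-=0$, and $\pi_v^+$ has the character of a degenerate principal series.
\item If $v$ is finite and $\tau_v$ is a discrete series, then $\pi_v^-\neq0$.
\item If $\tau_v$ is a real discrete series of weight at least $6$, then $\pi_v^+\oplus\pi_v^-$ is the sum of the Adams--Johnson packet, and $\pi_v^-$ contains a discrete series.
\end{enumerate}
\end{thmx}

The formula also holds for definite forms.

\begin{thmx}[\S\ref{ss:definite}]\label{thmC}
Let $F$ be totally real of degree $d$, and let $G^c$ be the form of $\ty F_4$ that is compact at every real place. Let $\tau$ be non-dihedral and holomorphic of weights at least $6$. Then
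\[
\cA_\tau(G^c)\cong W\otimes\bigoplus_{\prod_{v<\infty}\epsilon_v=(-1)^d\epsilon_\tau}\ \bigotimes_{v<\infty}{}'\,\pi_v^{\epsilon_v},
\]
where $W$ is the irreducible representation of $G^c(F\otimes\R)$ with the same infinitesimal character as $\bigotimes_{v\mid\infty}\pi^0_v$.
\end{thmx}

For example, a cuspidal eigenform of weight $k$ for $\SL_2(\Z)$ has $\epsilon_\tau=-i^k$. It lifts to the definite $\ty F_4$ exactly when $4\mid k$, and then with multiplicity one; this is one of the families in Shan's conjectural classification \cite[\S6.3]{Sha24}. It lifts to the split $\ty F_4$ for every $k$, and all these lifts are cuspidal.

\begin{remark}
We do not treat dihedral $\tau$. We do not determine the lengths of $\pi_v^\pm$ in general, nor whether $\pi_v^-$ is nonzero in real weights $2$ and $4$; Theorem \ref{thmA} holds in those weights regardless. We use the stabilized twisted trace formula \cite{MW16} and the classification for classical groups \cite{A13,Mok}. Their last missing inputs are supplied by the preprints \cite{AGIKMS,HD}.
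\end{remark}

Here is the strategy. Put $H=\PGSp_8$, the endoscopic group with dual $\Spin_9(\C)$. The stable trace formula expresses $\cA_\tau(G)$ as a term transferred from $H$ plus a stable term $S^G_c$. The stable term is only defined as the difference of the other two, so we need a second way to compute it. We use the fact that $G$ is a twisted endoscopic group of the split adjoint group $G'$ of type $\ty E_6$. The discrete spectrum of $G'$ is unknown too. But $\psi$ factors through a Levi subgroup of $\wh G'$ of type $\ty D_5$, so it is enough to show that part of this spectrum is empty.

\begin{thmx}[Theorems \ref{thm:E6} and \ref{thm:stable}]\label{thmD}
Let $\tau$ be non-dihedral. No discrete automorphic representation of $G'(\A_F)$ has Satake parameter $c_v$ for almost all $v$, and
\[
S^G_c=\frac{\epsilon_\tau}{2}\bigotimes_v(\pi_v^+-\pi_v^-).
\]
\end{thmx}

Suppose that $\Pi$ were such a cusp form on $G'$. The Eisenstein series on $\ty E_8$ induced from $\Pi\boxtimes\tau$ would have a pole at $s=\frac52$, and we show that its residue cannot be unitary. This pole is too far to the right to be cancelled by a central zero, which is why we need no non-vanishing hypothesis. Residual representations are excluded by a study of their exponents. The twisted trace formula of $G'$ is then left with a single term, the trace of an intertwining operator. The sign of this operator is the parity of an order of vanishing at $s=\frac12$, and so equals $\epsilon_\tau$.

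Several ideas here come from earlier work. The comparison of an ordinary and a twisted trace formula is Arthur's method \cite{A13}, adapted to $\ty G_2$ in \cite{GST,Tak}. Proposition \ref{prop:sign} is an analogue of his sign lemma. Playing poles of Eisenstein series against the unitary dual is an idea of H.~Kim \cite{Kim99}. Our passage from $\Sp_8$ to $\PGSp_8$, including the use of stability, follows Xu \cite{Xu16,Xu18}.

\subsection*{Outline}
We set up the groups and their trace formulas in \S\ref{s:groups}. In \S\ref{s:isolate}, we show that almost every term in these formulas vanishes at our parameter. We determine the near equivalence class on $\PGSp_8$ in \S\ref{s:H} and compute the twisted trace formula of $\ty E_6$ in \S\ref{s:twisted}. In \S\ref{s:F4}, we return to $\ty F_4$ and prove the main theorems.

\subsection*{Notation}
Throughout, $\tau$ is non-dihedral, so $\Ad\tau=\Sym^2\tau$ is cuspidal. Write $S_n$ for the $n$-dimensional irreducible representation of $\SL_2(\C)$. An \emph{eigensystem} is a family of semisimple classes in a dual group, indexed by almost all places and taken up to finitely many changes. Discrete automorphic representations have unitary central character. We identify representations with their characters, and virtual characters have complex coefficients. Parabolic induction is normalized, and density means Dirichlet density.

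\section{The groups $\ty F_4$, $\PGSp_8$, and $\ty E_6$}\label{s:groups}

This section fixes the root data and states the results on endoscopy that we use.

\subsection{The parameter}
Let $\theta$ be the pinned involution of $G'$. We have $\wh H\subseteq\wh G=(\wh G')^\theta$, and $\wh G'$ is simply connected. Its $27$-dimensional representation $V$ satisfies
\begin{equation}\label{eq:27}
V\circ\psi=\one\oplus\one\oplus(S_3\boxtimes S_3)\oplus(S_2\boxtimes S_4)\oplus(S_4\boxtimes S_2).
\end{equation}
The element $z=\psi(-1,1)=\psi(1,-1)$ generates the center of $\wh H$. We write $c$ for the eigensystem $(c_v)_v$ in any group containing $\wh H$. By \cite{KSh}, $V(c)$ is the eigensystem of an isobaric representation of $\GL_{27}$. Exactly two of its cuspidal constituents are Hecke characters, because $\Sym^3\tau$ is cuspidal or a sum of two cusp forms on $\GL_2$.

Define $\nu$ by $\psi(1,\diag(q^{1/2},q^{-1/2}))=q^\nu$, and let $V(j)$ be its $j$-eigenspace in $V$. The first $\SL_2$ acts on $V(\frac32)$, $V(1)$, and $V(-\frac32)$ by $S_2$, $S_3$, and $S_2$.

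\subsection{Parabolic subgroups}\label{ss:parabolics}
In Bourbaki's numbering for $\ty E_6$, we may take $\nu$ to be $\frac12$ on $\alpha_3$ and $\alpha_5$ and $0$ on the other simple roots. Let $Q=LU$ be the corresponding $\theta$-stable parabolic subgroup of $G'$. Then $L$ has type $\ty A_2+2\ty A_1$, and $\theta$ swaps the two factors $\ty A_1$. The standard representations of the three factors of $\wh L$ are $V(1)$ and $V(\pm\frac32)$. Recording the coefficients $(i,j)$ of $\alpha_3$ and $\alpha_5$, the relative roots in $U$ are
\[
(1,0),\quad(2,1),\quad(1,1),\quad(2,2),\quad(1,2),\quad(0,1).
\]
On $(i,j)$, the value of $\nu$ is $(i+j)/2$. The first $\SL_2$ acts on the dual root spaces for $(1,0)$ and $(0,1)$ by $S_3\otimes S_2$, and on those for $(2,1)$ and $(1,2)$ by $S_2$.

Let $\omega$ take the value $i-j$ on $(i,j)$, and let $P=MN$ be the parabolic subgroup that it defines. Then $M$ is $\theta$-stable of type $\ty D_5$, while $\theta\omega=-\omega$ and $\theta P=\overline P$. The group $P$ is not self-associate. Write $M_{\rm ad}=\PGSO_{10}$, whose dual $\Spin_{10}(\C)\subseteq\wh M$ contains $\wh H$. Semisimple classes of $\wh H$ inject into those of $\wh M$, and those of $\wh G$ inject into those of $\wh G'$. We note two facts about these root systems.
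\begin{enumerate}
\item[(R1)] Let $\gamma$ be a relative root outside $M$. The Levi subgroup $L_\gamma$ generated by $L$ and $\pm\gamma$ has type $\ty A_4+\ty A_1$ or $2\ty A_2+\ty A_1$. In the relevant factor, $L$ is the Levi subgroup $\GL_3\times\GL_2\subseteq\GL_5$ or $\GL_2\times\GL_1\subseteq\GL_3$. Neither is self-associate.
\item[(R2)] Write $V=V_1\oplus V_{10}\oplus V_{16}$ under $\wh M$. Let $w$ be a Weyl element of $\wh G'$ such that $w\nu$ vanishes on $V_1$. Then either $w$ lies in the Weyl group of $\wh M$, or the eigenvalues of $w\nu$ on $V_{10}$ are $\pm\frac32,\pm\frac12,\pm\frac12,\pm\frac12,0,0$.
\end{enumerate}
To check (R2), write $\nu=(1,1,1,0,0)$ in the usual coordinates for $\ty D_5$. The weights of $V$ killed by $\nu$ are that of $V_1$ and $\pm e_4,\pm e_5$. The $10$-dimensional constituent for the stabilizer of $e_4$ consists of $-e_4$, the weight of $V_1$, and the eight weights of $V_{16}$ with fourth coordinate $-\frac12$. The other three cases are the same.

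\subsection{Standard modules}\label{ss:standard}
The centralizers of $\nu$ in $\wh G$ and $\wh H$ coincide. So $G$ and $H$ share a maximal Levi subgroup $L_0$, a quotient of $\GL_3\times\GL_2$ by a central $\GL_1$. Inflate $\varrho=\Ad\tau\boxtimes\tau$ to $L_0$ and $\varrho'=\Ad\tau\boxtimes\tau\boxtimes\tau$ to $L$ from their adjoint groups. Let $\theta$ act on $\varrho'$ by swapping the last two factors.

The exponents of $\tau_v$ are at most $\frac7{64}<\frac18$ at every place \cite{BB}. Hence inducing $\varrho_v\otimes e^\nu$ to $G$ and $H$, and $\varrho'_v\otimes e^\nu$ to $M$ and $G'$, gives standard modules. Their Langlands quotients are denoted, in this order, by
\[
\pi_v^0,\qquad\sigma_v^0,\qquad\Sigma_v^0,\qquad\Pi_v^0.
\]
The last two inherit an action of $\theta$. We say that a virtual character, twisted or not, has \emph{leading term} $\pi$ if it equals $\pi$ plus a combination of irreducible characters whose Langlands exponents have strictly smaller norm. One gets the same notion by using standard characters.

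\subsection{Local transfer}\label{ss:transfer}
We use Whittaker-normalized transfer factors, and we write $\Tran$ for the transfer of stable distributions. It takes virtual characters to virtual characters, preserves temperedness, and commutes with parabolic induction; see \cite{A96,She} and \cite[IV, XI]{MW16}.

The groups $G$ and $H$ are the principal endoscopic groups of $G'\theta$ and $M_{\rm ad}\theta$. In these two cases the transfer factor is trivial, and $\Tran$ composes a stable character with the norm map. On the Levi subgroups, it takes $\varrho_v\otimes e^\nu$ to $\varrho'_v\otimes e^\nu$, since the twisted character of $\tau_v\boxtimes\tau_v$ at $(x,y)\theta$ is the character of $\tau_v$ at $xy$. Therefore the transfers $H\to G$, $H\to M_{\rm ad}\theta$, and $G\to G'\theta$ match up the four leading terms above.

The transfer $G\to G'\theta$ is injective on stable virtual characters, because every strongly regular stable class of $G(F_v)$ is a norm. To see this, replace $G'$ by its extension by $\GL_1$, the similitude group of the cubic form on $27$ variables. On a maximal torus, the kernel of the norm is then the connected centralizer of a $\Spin_8$. Its characters on the three $8$-dimensional constituents form a Galois-stable basis, so it has trivial $H^1$.

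For finite $v$, we need slightly more. The map $f\mapsto f^G$ is onto the stable orbital integrals of $G(F_v)$, and every twisted virtual character that factors through it is the transfer of a stable virtual character. This follows from \cite[I.4.11, XI.4--5]{MW16} as in \cite[Corollary 2.1.2]{A13}, since the Levi subgroups of $G$ and $G'\theta$ correspond and have the same Weyl groups.

\subsection{Trace formulas}\label{ss:TF}
Let $X$ be a reductive group or twisted space, and let $x$ be an eigensystem. Write $I^X_x$ for the $x$-part of the discrete part of the trace formula. It is the trace on the $x$-part of the discrete spectrum, plus terms attached to discrete representations of proper Levi subgroups whose eigensystems map to $x$. By \cite[X.8.1]{MW16},
\begin{equation}\label{eq:stab}
I^X_x=\sum_J\iota(X,J)\sum_{y\mapsto x}\Tran(S^J_y),
\end{equation}
where $J$ runs over the elliptic endoscopic data and $S^J_y$ is stable. This holds for each infinitesimal character separately. Where \cite{MW16} uses $K$-spaces, we take test functions supported on one component.

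In our four cases the dual group is simply connected. So the elliptic data are split, and they are read off from affine Dynkin diagrams. In the table, a dot denotes a central product.
\[
\begin{array}{c|l|l}
X&\text{main }\wh J&\text{other }\wh J\\\hline
G&\wh G,\ \wh H&\Sp_6\cdot\SL_2,\ \ \SL_3\cdot\SL_3,\ \ \Spin_6\cdot\Spin_3\\
H&\wh H&\Spin_8,\ \ \Spin_6\cdot\Spin_3,\ \ \Spin_5\cdot\Spin_4\\
G'\theta&\wh G&\Sp_8/\pm1,\ \ \SO_6\cdot\SL_2,\ \ \SL_3\cdot\SL_3,\ \ \Spin_7\cdot\Spin_3\\
M_{\rm ad}\theta&\wh H&\Spin_7\cdot\Spin_3,\ \ \Spin_5\cdot\Spin_5
\end{array}
\]
For the main groups, the formula of \cite[VI.5.1]{MW16} gives $\iota(G,H)=\frac12$ and $\iota=1$ in the other cases. We call the groups in the last column \emph{small}. Every proper Levi subgroup of $\wh G$ or $\wh H$ is a Levi subgroup of a small group. The small groups act on $V$ in one of three ways:
\begin{enumerate}
\item[(a)] For $\Sp_8/\pm1$, $\Sp_6\cdot\SL_2$, $\Spin_5\cdot\Spin_5$, $\Spin_5\cdot\Spin_4$, and $\SO_6\cdot\SL_2$, we have $V\oplus\one=\wedge^2V_8$. Here $V_8$ is symplectic, except that in the last case it is the sum of the two standard representations.
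\item[(b)] For $\SL_3\cdot\SL_3$, we have $V=(V_3\otimes V_3')\oplus(V_3\otimes V_3')^\vee\oplus(V_3'\otimes V_3'^\vee)$.
\item[(c)] The groups $\Spin_8$, $\Spin_7\cdot\Spin_3$, and $\Spin_6\cdot\Spin_3$ lie in $\Spin_{10}$ in the standard way.
\end{enumerate}

\section{Isolating the parameter}\label{s:isolate}

We now find out which groups in \eqref{eq:stab} can contribute to $c$. We compare sizes of Satake parameters at most places, and we test unitarity at one well-chosen place.

\subsection{Eigensystems}
The \emph{exponent} of $x\in\C^\times$ at $v$ is $\log_{q_v}|x|$. We say that a statement about exponents holds \emph{approximately} if, for every $\delta>0$, it holds up to an error $\delta$ outside a set of places of density zero. We use two facts about a unitary cusp form on $\GL_m$. Its exponents are symmetric about $0$ and at most $\frac12-\frac1{m^2+1}$ \cite{LRS}. If $m\leq4$, they are approximately $0$ \cite[\S6]{Kim03}. In particular, the exponent of $c_v$ is approximately $\nu$.

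\begin{lemma}\label{lem:density}\hfill
\begin{enumerate}
\item Let $\Pi$ and $\Pi'$ be isobaric representations of $\GL_n$ with $n\leq4$, where the constituents of $\Pi'$ lie in $\{\one,\tau,\Ad\tau\}$. If they agree at a set of places of density one, then $\Pi\cong\Pi'$.
\item No Hecke character takes the value $t_v^{\pm1}$ at a set of places of density one.
\item There are infinitely many $v$ with $t_v^{\pm1}=e^{i\vartheta}$ and $0<\vartheta<2\pi/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_v$ for the trace of a Satake parameter. In (1), the constituents of $\Pi$ are unitary, by their exponents. By Rankin--Selberg theory, the multiplicity of $\Pi_0\in\{\one,\tau,\Ad\tau\}$ in $\Pi$ is the Dirichlet mean of $a_v(\Pi)a_v(\Pi_0)$. Now $a_v(\Pi)$ has bounded second moment, and $a_v(\Pi_0)$ has bounded fourth moment by \cite{Kim03}. So a set of density zero does not affect the mean, which proves (1). For (2), apply (1) to $\chi\boxplus\chi^{-1}$ and $\tau$. For (3), the real numbers $(a_v(\tau)+1)(a_v(\tau)-2)$ have mean $-1$, so $-1<a_v(\tau)<2$ infinitely often.
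\end{proof}

We call the places in (3) \emph{good}. At a good place, $t_v$, $t_v^2$, and $t_v^3$ are all different from $1$.

\begin{lemma}\label{lem:unitary}
Let $x$ be the Satake parameter of a unitary unramified representation of a split adjoint $p$-adic group, and let $x_e$ be its elliptic part. Suppose that $\{\pm\beta\}$ is an irreducible component of the root system $\{\gamma\mid\gamma(x_e)=1\}$. Then $q^{-1}\leq\beta(x)\leq q$.
\end{lemma}
\begin{proof}
By Barbasch--Moy \cite{BM}, the parameter $xx_e^{-1}$ is unitary for the split group dual to the centralizer of $x_e$. That group has a factor of type $\ty A_1$ corresponding to $\beta$, for which the bound is classical.
\end{proof}

\begin{lemma}\label{lem:M}
Let $x$ be an eigensystem in $\wh M$ that maps to $c$ in $\wh G'$. Suppose that $V_1(x)$ comes from a unitary Hecke character and that $V_{10}(x)$ comes from an isobaric representation. Then $x=c$ in $\wh M$.
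\end{lemma}
\begin{proof}
Consider the places where the exponent of $t_v$ is small; they have density one. Write $x_v=wc_v$ and apply (R2). The exponents of one cuspidal constituent of $V_{10}(x)$ lie in an interval of length at most $1-\frac2{101}$. So if the second case of (R2) occurs at one such place, the constituent with an exponent near $\frac32$ is a Hecke character. Its value is then $q_v^{3/2}t_v^{\pm1}$ at all such places, contrary to Lemma \ref{lem:density}.(2). Hence $x_v$ is $\wh M$-conjugate to $c_v$ on a set of density one.

It follows that $V_1(x)$ is trivial. Sort the constituents of $V_{10}(x)$ by whether their exponents are near $1$, $0$, or $-1$. Lemma \ref{lem:density}.(1) then gives $V_{10}(x)=V_{10}(c)$. So for almost all $v$, the class $x_v$ lies in $\Spin_{10}$ and equals $c_v$ or $zc_v$. If $zc_v$ and $c_v$ are conjugate in $\wh G'$, then their largest eigenvalues on $V$ show that $t_v=\pm i$. In that case they are already conjugate under the image of $\psi$.
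\end{proof}

By \cite{A13}, the lemma applies to every automorphic eigensystem of $H$ that maps to $c$ in $\wh G$. It also applies to discrete representations of $M$. Indeed, $V_{10}$ is dual to a homomorphism $\GSpin_{10}\to M$, and automorphic representations of split general spin groups have weak transfers to general linear groups \cite{CFK}.

\subsection{The small groups}

\begin{prop}\label{prop:small}
Let $J$ be obtained from a small group by passing any number of times to an elliptic endoscopic group, and then to a Levi subgroup, not necessarily proper. No discrete automorphic representation of $J$ has an eigensystem that maps to $c$ in $\wh G'$.

Consequently, $S^J_y=0$ whenever $J$ is small and $y$ maps to $c$.
\end{prop}
As usual, $J$ is replaced by a $z$-extension when necessary.
\begin{proof}
The second statement follows from the first by \eqref{eq:stab} and induction. So suppose that there is such a representation.

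\textbf{Case 1.} $\wh J$ has a factor of type $\ty C_3$ or $\ty C_4$. All centralizers that contain such a factor are connected. So $J$ is split, and $\wh J$ is the quotient by $\pm1$ of $\Sp_8$, $\Sp_6\times\Sp_2$, or $\Sp_6\times\GL_1$. At a good place $v$, lift the Satake parameter to this cover. The lift is still the parameter of a unitary representation, since an isogeny has finite cokernel on $F_v$-points.

Let $x_1^{\pm1},\dots,x_4^{\pm1}$ be its eigenvalues on $V_8$. Comparing $\wedge^2V_8$ with \eqref{eq:27}, their exponents must be $(1,\frac12,\frac12,0)$. Unitarity makes the eigenvalues stable under complex conjugation, so we may assume that $x_1=q_v$. The eigenvalues on $V$ of exponents $\frac32$ and $1$ then give $\{x_2,x_3\}=\{q_v^{1/2}t_v^{\pm1}\}$ and $x_4=t_v^{\pm2}$. Now $x_1$ does not belong to a factor $\GL_1$, since the central character is unitary. Lemma \ref{lem:unitary}, applied to the root with value $x_1^2=q_v^2$, gives a contradiction.

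\textbf{Case 2.} The factors of $\wh J$ have types $\ty A_n$ with $n\leq3$, $\ty B_2$, or $\ty B_3$, or else $J=\PGSO_8$. Restrict the representation to the simply connected factors, or to $\SO_8$. By \cite{MW89,Mok,A13}, each factor acquires an Arthur parameter $\boxplus_i\Pi_i[d_i]$. The exponents of every $\Pi_i$ are approximately $0$. For type $\ty A$, this holds because $\Pi_i$ has degree at most $4$. For the other types, the nonzero weights of the standard representation are roots or weights of $V$. So the exponents are approximately in $\frac12\Z$, and we apply \cite{LRS}.

Let $e$ be the nilpotent element of the Lie algebra of $\wh J$ given by the $d_i$. Comparing exponents at places where $J$ splits, we see that $e$ has Jordan type $[4^2,3^3,2^4,1^2]$ on $V$. We go through the cases of \S\ref{ss:TF}.

In case (a), there is no block of size $5$ or more on $\wedge^2V_8$, and there are two of size $4$. This forces the type $[3,2,2,1]$ on $V_8$. That type is not symplectic, and it is not the sum of an orthogonal partition of $6$ and a symplectic partition of $2$.

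In case (b), the same reasoning shows that $e$ has type $[3]$ on $V_3$ and $[2,1]$ on $V_3'$. In case (c), (R2) shows that $e$ has type $[3,3,3,1]$ on $V_{10}$, because $[4,2,2,1,1]$ is not orthogonal. This excludes $\Spin_8$, and $e$ has type $[3,3,1]+[3]$ in $\Spin_7\cdot\Spin_3$.

Thus $e$ is regular in the factor $Y=\SL_3$ or $Y=\Spin_3$. Every group in the chain leading to $\wh J$ is then $Y\cdot K$, where $K$ has maximal rank in the other factor and contains the other component of $e$. Either $K$ is one of the simply connected groups $\SL_3$, $\Spin_7$, $\Spin_6$, or $e$ is regular in $Y\cdot K$ and the chain stops. Each endoscopic element is central in $Y$, so all the centralizers in the chain are connected. Hence $J$ is split, with the obvious $L$-embedding.

In case (b), $K=\SL_3$ is impossible, since discrete parameters of $\GL_3$ have rectangular partitions. Otherwise $e$ is regular, so our representation is a character. This contradicts Lemma \ref{lem:density}.(2). In case (c), the part of $V$ of exponent $1$ consists of the top weight of $Y$ and a plane in the standard representation of $\Spin_7$. The former has eigenvalue $q_v$, and the latter is given by an isobaric representation $\Pi|\cdot|$ of $\GL_2$. So $\Ad\tau$ agrees with $\one\boxplus\Pi$ on a set of density one, contrary to Lemma \ref{lem:density}.(1).
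\end{proof}

\subsection{Cusp forms on $\ty E_6$}

\begin{prop}\label{prop:E8}
No cuspidal representation of $G'(\A_F)$ has eigensystem $c$.
\end{prop}
\begin{proof}
Let $\Pi$ be one. Inflate $\Pi\boxtimes\tau$ to the maximal Levi subgroup of type $\ty E_6+\ty A_1$ of the split group $\ty E_8$, and form its Eisenstein series. Under $\wh G'\cdot\SL_3$, we have
\[
\mathfrak e_8=\mathfrak e_6\oplus\mathfrak{sl}_3\oplus(V\otimes\C^3)\oplus(V\otimes\C^3)^\vee.
\]
The induced representation has Satake parameter
\[
x_v(s)=\big(c_v,\diag(q_v^st_v,\,q_v^st_v^{-1},\,q_v^{-2s})\big).
\]
Outside a finite set $S$, the intertwining operator in the constant term acts on the spherical vector by $\prod_{i=1}^3L^S(is,r_i)/L^S(1+is,r_i)$. Here $r_1=V\otimes\C^2$, $r_2=V^\vee$, and $r_3=\C^2$. By \eqref{eq:27}, $L^S(s,r_1)$ is the product of the partial $L$-functions
\[
L(s,\tau)^2\prod_{j=0,\pm1}L(s+j,\Ad\tau\times\tau)\prod_{j=\pm\frac12,\pm\frac32}L(s+j,\tau\times\tau)\prod_{j=\pm\frac12}L(s+j,\Sym^3\tau\times\tau).
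\]
At $s=\frac52$, the factor $L(s-\frac32,\tau\times\tau)$ has a pole. All other Euler products in the constant term converge absolutely there. A standard local intertwining operator does not vanish identically at any point. So the Eisenstein series has a pole at $s=\frac52$, and its residue is square-integrable \cite[IV.3.11]{MW95}. Hence $x_v(\frac52)$ is a unitary parameter for almost all $v$.

Take $v$ good. The elliptic part of $x_v(\frac52)$ is $\lambda(t_v)$, where $\lambda$ is the cocharacter $t\mapsto(\psi(\diag(t,t^{-1}),1),\diag(t,t^{-1},1))$. Let $u_1,u_2,u_3$ be the basis of $\C^3$, and let $\beta$ be the root of $V_1\otimes u_3$. Then $\langle\beta,\lambda\rangle=0$. Up to sign, the other roots on which $\lambda$ is even are those of
\[
\mathfrak{so}_{10},\qquad\mathfrak{sl}(\C u_1\oplus\C u_2),\qquad V_{10}\otimes u_3,\qquad V_{16}\otimes(\C u_1\oplus\C u_2).
\]
They are all orthogonal to $\beta$; for the last two, the inner products are $-\frac23+\frac23$ and $\frac13-\frac13$. The odd values of $\lambda$ on roots are $\pm1$ and $\pm3$, and $t_v,t_v^3\neq1$. So Lemma \ref{lem:unitary} applies to $\beta$. But $\beta(x_v(\frac52))=q_v^{-5}$, a contradiction.
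\end{proof}

\subsection{The discrete spectrum of $\ty E_6$}

\begin{lemma}\label{lem:support}
Let $\rho$ be a unitary cuspidal representation of a Levi subgroup $L'$ of $G'$, and let $\lambda\in\mathfrak a_{L'}^*$. Suppose that the eigensystem of $\rho\otimes e^\lambda$ maps to $c$. Up to conjugacy, either $L'=M$, or $L'=L$ and $\lambda=\nu$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:E8}, $L'\neq G'$. If $L'$ has type $\ty D_4$, then $V$ is the sum of three characters and three $8$-dimensional representations. Each of the latter is dual to a homomorphism $\GSpin_8\to L'$. By \cite{CFK}, the isobaric representation $V(c)$ then has at least three characters among its constituents. But it has only two.

It remains to treat $L'$ with all factors of type $\ty A$. We claim that the exponents of $\rho$ are approximately $0$. Only factors $\GL_5$ and $\GL_6$ need an argument. The differences of their exponents are values of roots, so they are approximately in $\frac12\Z$. By symmetry and \cite{LRS}, the only alternative to $0$ is $(\frac14,\frac14,\frac14,-\frac14,-\frac14,-\frac14)$. This would put a subsystem $2\ty A_2$ in $\wh L$, which is impossible.

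Hence we may assume that $\lambda=\nu$, so $L'\subseteq L$. The representations $V(\pm\frac32)$ and $V(1)$ of $\wh L'$ give isobaric representations that agree with real twists of $\tau$ and $\Ad\tau$ on a set of density one. By Lemma \ref{lem:density}.(1), they are cuspidal. So $L'=L$.
\end{proof}

\begin{theorem}\label{thm:E6}
Suppose that a Levi subgroup $M'$ of $G'$, possibly $G'$ itself, has a discrete automorphic representation whose eigensystem maps to $c$. Then $M'$ is conjugate to $M$. When $M'=M$, the eigensystem is $c$ in $\wh M$, so the representation factors through $M_{\rm ad}$.
\end{theorem}
\begin{proof}
The last sentence is Lemma \ref{lem:M}. For the first, apply Lemma \ref{lem:support} to the cuspidal support. If it lies on $M$, then $M'=M$, because a maximal parabolic that is not self-associate supports no residual spectrum. If it lies on $L$, then $\nu$ is in the span of the roots of $M'$. Since $\nu$ is proportional to the relative root $(1,1)$, this leaves $M'=M$ and $M'=G'$.

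Suppose that $M'=G'$, and let $\varphi\neq0$ be a form in the representation. The normalizer of $L$ preserves $\pm(1,1)$, as these are the only relative roots whose doubles are roots. So the exponents of $\varphi$ along any parabolic $Q'$ with Levi $L$ have real part $\lambda=\pm\nu$. Among the pairs $(Q',\lambda)$ that occur, choose one such that $\lambda$ is positive on as many roots of $Q'$ as possible.

By Langlands' criterion \cite[I.4.11]{MW95}, $\lambda$ is a combination of the two simple roots of $Q'$ with strictly negative coefficients. So neither simple root is proportional to $\lambda$, and one of them, say $\gamma$, has $\langle\lambda,\gamma^\vee\rangle<0$. Let $Q''$ be adjacent to $Q'$ across $\gamma$. By maximality, $(Q'',\lambda)$ does not occur.

Now take the constant term of $\varphi$ along $L_\gamma Q'$, and project it to the central exponent given by $\lambda$. This central exponent is nonzero, so the projection discards $-\lambda$. We get a nonzero automorphic form on $L_\gamma$, supported on $L$, whose only exponent is $\lambda$ along $Q'\cap L_\gamma$. After passing to a central eigenvector, it is square-integrable modulo the center, by Langlands' criterion. This contradicts (R1).
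\end{proof}

Combining these results with \eqref{eq:stab} gives the four identities that we need.

\begin{corollary}\label{cor:identities}
Define $\cA_\tau(H)$ and $\cA_\tau(M_{\rm ad})$ in the same way as $\cA_\tau(G)$. Then $\cA_\tau(H)=S^H_c$ is stable, and
\begin{align}
\cA_\tau(G)&=S^G_c+\tfrac12\Tran\cA_\tau(H),\label{eq:G}\\
\tr\big(\theta f\mid\cA_\tau(M_{\rm ad})\big)&=\big(\Tran\cA_\tau(H)\big)(f),\label{eq:M}\\
\tfrac12\tr\big(\mathcal M_{P|\overline P}(0)\,\theta f\mid I_P(\cA_\tau(M_{\rm ad}))\big)&=\big(\Tran S^G_c\big)(f),\label{eq:E6}
\end{align}
where $\mathcal M_{P|\overline P}(s)$ is the global intertwining operator at $s\omega$.
\end{corollary}
\begin{proof}
Proposition \ref{prop:small} removes the small groups and the proper Levi subgroups of $G$ and $H$. Lemma \ref{lem:M} shows that $c$ is the only eigensystem of $H$ that contributes to \eqref{eq:G}. Theorem \ref{thm:E6} removes every term of $I^{M_{\rm ad}\theta}_c$ and $I^{G'\theta}_c$ except the one attached to $M$. The Weyl group of $M$ in $G'$ is trivial, and its twisted Weyl set is $\{\theta\}$. So the coefficient of this term in $I^{G'\theta}_c$ is $|\det(\theta-1\mid\mathfrak a_M)|^{-1}=\frac12$ \cite[X.5.1]{MW16}.
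\end{proof}

\section{Automorphic representations of $\PGSp_8$}\label{s:H}

We determine $\cA_\tau(H)$ from Arthur's results for $\Sp_8$. Xu \cite{Xu18} carries out this kind of passage for generic parameters. Ours is not generic, but its local packets are small enough to handle directly.

\subsection{Local $A$-packets}
The group $H(F_v)$ acts on the $A$-packet of $\Sp_8(F_v)$ with parameter $\Ad\tau_v\boxtimes S_3$. This packet contains the constituents of $\sigma_v^0$ \cite[Proposition 7.4.1]{A13}. The sum of its members is stable, because $-1$ acts trivially on $S_3$. Call $v$ \emph{special} if $\tau_v$ is a twist of the Steinberg representation or a real discrete series.

\begin{lemma}\label{lem:Sp8}
The packet is multiplicity free. If $v$ is not special, it is a single $H(F_v)$-orbit. If $v$ is special, then
\begin{enumerate}
\item it consists of two orbits, and neither has a stable sum,
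\item at most one irreducible representation $\sigma^1_v$ of $H(F_v)$ lies over the second orbit and makes $\sigma_v^0+\sigma_v^1$ stable,
\item this sum has leading term $\sigma_v^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
When $\tau_v$ is induced from a character $\mu$, the packet consists of the constituents of the representation induced from $(\mu^2\circ\det)\boxtimes\one$ on $\GL_3\times\Sp_2$. If $\mu$ is not unitary, its exponent has absolute value less than $\frac18$. Then no root outside the Levi subgroup is integral, and the induced representation is irreducible. So assume that $\tau_v$ is tempered.

\emph{Finite places that are not special.} The parameter is trivial on the Deligne $\SL_2$, so the packet is Aubert dual to a tempered $L$-packet \cite{AGIKMS}. Its component group is that of the parameter $\Ad\tau_v$ for $\SL_2$. As for $\SL_2$, this group injects into the quadratic characters of $F_v^\times$, by the determinants of the orthogonal summands. Hence $H(F_v)$ acts transitively \cite{Xu16}.

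\emph{Archimedean places that are not special.} Here the Richardson orbit is $[3,3,2]$. Its centralizer in the adjoint group is connected, so the moment map is birational. The wave front cycle of the induced representation therefore contains each $F_v$-form of the orbit at most once \cite{Bar}. The representation is unitary and the corresponding generalized Verma module is irreducible, so every summand has the same annihilator. Thus every summand contributes to the cycle. As $H(F_v)$ permutes the $F_v$-forms transitively, it permutes the summands transitively.

\emph{Finite special places.} The parameter is $S_3\boxtimes S_3$. By M\oe glin's formula \cite{Moe}, the packet has two members. One is the Langlands quotient. The other is the supercuspidal member of the four-element $L$-packet for $S_5\oplus S_3\oplus S_1$, and it is not stable. This gives (1) and (3). By \cite[\S4]{Xu18}, a stable combination of representations over this $L$-packet is a combination of twists of one packet sum, which restricts onto the whole $L$-packet. So a nonzero stable combination cannot be supported over one member. Applying this to the difference of two candidates gives (2).

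\emph{Real special places.} Let $k\geq2$ be the weight. By \cite{MR}, the packet consists of the weakly fair modules $A_{\mathfrak q}(\lambda)$ attached to $\mathrm U(p,3-p)\times\Sp_2(\R)$ for $0\leq p\leq3$. The moment map is birational, and the closure of $[3,3,2]$ is normal \cite{KP}. So each module is irreducible or zero \cite[Chapter VIII]{KV}. The group $H(\R)$ exchanges $p$ and $3-p$.

The modules for $p=0,3$ are the lowest weight module with lowest $K$-type $(k+1,k+1,k+1,3)$ and its dual. Their Langlands exponent is $(1,0,0,0)$, whereas $\nu=(1,1,1,0)$. So they form the second orbit, only one representation of $H(\R)$ lies over it, and (3) holds. On the compact Cartan subgroup, the Weyl numerator of their sum contains the exponent $(k,k-1,k-2,-1)$. All its exponents have coordinate sum at least $3k-4$ in absolute value. A stable character would also contain $(k,1-k,k-2,-1)$, whose sum is $k-2$. This proves (1).
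\end{proof}

\subsection{The global packet}

\begin{prop}\label{prop:H}
At every special place, $\sigma_v^1$ exists. Put $\sigma_v=\sigma_v^0\oplus\sigma_v^1$ at these places and $\sigma_v=\sigma_v^0$ at the others. Then each $\sigma_v$ is stable, and $\cA_\tau(H)\cong\bigotimes'_v\sigma_v$.
\end{prop}
\begin{proof}
Let $H_1$ be the image of $\Sp_8(\A_F)$ in $H(\A_F)$. The quotient $H(\A_F)/H(F)H_1$ is compact, and its characters are the quadratic Hecke characters $\chi$. The discrete spectrum of $H$ is induced from the representation of $H(F)H_1$ on the discrete spectrum of $\Sp_8$ with trivial central character; see \cite[\S5]{Xu16}. Since $\Ad\tau[3]$ is a simple parameter, its near equivalence class on $\Sp_8$ is the whole global packet, with each member occurring once \cite[Theorem 1.5.2]{A13}.

Let $\mathcal O$ be an $H(\A_F)$-orbit in this packet with trivial central character, and let $\sigma$ be an irreducible representation over it. Its Satake parameters are $c_v$ or $zc_v$. If $\sigma\otimes\chi$ is nearly equivalent to $\sigma$, then $t_v=\pm i$ at almost all $v$ with $\chi_v\neq1$. Then $\tau\otimes\chi\cong\tau$, so $\chi=1$.

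Restriction to $H_1$ is multiplicity free \cite{AP}. So the characters of $H(\A_F)/H_1$ that fix $\sigma$ are exactly those trivial on the stabilizer of a member of $\mathcal O$. By the previous paragraph, $H(F)$ therefore acts transitively on $\mathcal O$. By Clifford theory, the discrete spectrum over $\mathcal O$ is $\bigoplus_\chi\sigma\otimes\chi$ for a suitable $\sigma$. Its summands have distinct eigensystems. Hence $\cA_\tau(H)$ has at most one irreducible summand over each orbit.

The Eisenstein series on $H$ induced from $\varrho$ has a pole at $\nu$, coming from the pole of $L(s,\Ad\tau\times\Ad\tau)$ at $s=1$. Its residue shows that $\bigotimes'_v\sigma_v^0$ occurs in $\cA_\tau(H)$. Now take any summand with component $\sigma_v^0$ at a special place $v$, and fix its components away from $v$. Because $\cA_\tau(H)$ is stable, the components at $v$ that occur with them have a stable sum. By Lemma \ref{lem:Sp8}, this sum is $\sigma_v^0+\sigma_v^1$. Changing one special place at a time, we obtain a summand over every orbit, and these are the summands of $\bigotimes'_v\sigma_v$.
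\end{proof}

Let $B_v$ and $T_v$ be the transfers of $\sigma_v$ to $G(F_v)$ and to $M_{\rm ad}(F_v)\theta$. They depend only on $\tau_v$, and their leading terms are $\pi_v^0$ and $\Sigma^0_v$.

\section{From $\PGSp_8$ to $\ty E_6$: the root number}\label{s:twisted}

In this section, we compute the left hand side of \eqref{eq:E6}. We first find the action of the intertwining operator on one constituent, and then we factor the trace.

\subsection{The intertwining operator}
Realize $\Sigma^0=\bigotimes'_v\Sigma_v^0$ in $\cA_\tau(M_{\rm ad})$ as the residue at $\nu$ of the Eisenstein series on $M$ induced from $\varrho'$. The pole again comes from $L(s,\Ad\tau\times\Ad\tau)$. The action of $\theta$ on these automorphic forms is the product of the local actions of \S\ref{ss:standard}. Put $Q_1=(Q\cap M)N$ and $Q_2=(Q\cap M)\overline N=\theta Q_1$.

\begin{prop}\label{prop:sign}
The representation $\Pi^0=\bigotimes'_v\Pi_v^0$ occurs once in $I_P(\Sigma^0)$, and $\mathcal M_{P|\overline P}(0)\,\theta$ acts on it as $\epsilon_\tau$ times the action of $\theta$ from \S\ref{ss:standard}.
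\end{prop}
\begin{proof}
Let $\mathcal R$ be the residue map for $M$, induced to $G'$. Define maps from $I_Q(\varrho',\nu+s\omega)$ to $I_P(\Sigma^0,s\omega)$ and $I_{\overline P}(\Sigma^0,s\omega)$ by
\[
\Phi(s)=\mathcal R\circ\mathcal M_{Q_1|Q}(\nu+s\omega),\qquad\overline\Phi(s)=\mathcal R\circ\mathcal M_{Q_2|Q}(\nu+s\omega).
\]
The functional equation of the intertwining operators gives $\mathcal M_{P|\overline P}(s)\overline\Phi(s)=\Phi(s)$. Since $\theta$ fixes $Q$ and $\nu$ and negates $\omega$, we have $\theta\,\Phi(-s)=\overline\Phi(s)\,\theta$. Hence
\begin{equation}\label{eq:FE}
\mathcal M_{P|\overline P}(s)\,\theta\,\Phi(-s)=\Phi(s)\,\theta.
\end{equation}

The roots that separate $Q$ from $Q_1$ are $(0,1)$ and $(1,2)$. So on vectors that are spherical outside $S$, the operator $\mathcal M_{Q_1|Q}(\nu+s\omega)$ is
\[
\frac{L^S(\frac12-s,\Ad\tau\times\tau)\,L^S(\frac32-s,\tau)}{L^S(\frac32-s,\Ad\tau\times\tau)\,L^S(\frac52-s,\tau)}
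\]
times the local intertwining integrals at $S$. These integrals converge near $s=0$. Their composite with $\mathcal R$ is nonzero at $s=0$, because it is a factor of the long intertwining operator of a standard module. Thus $\Phi(s)=s^r\Phi_0+O(s^{r+1})$ with $\Phi_0\neq0$, where $r$ is the order of vanishing of $L^S(s,\Ad\tau\times\tau)$ at $\frac12$. The local $L$-factors are finite at $\frac12$, so
\[
(-1)^r=\epsilon(\tfrac12,\Ad\tau\times\tau)=\epsilon_\tau.
\]

The image of $\Phi_0$ is a quotient of the standard module $I_Q(\varrho',\nu)$ and a subrepresentation of the unitary representation $I_P(\Sigma^0)$. So it is $\Pi^0$. It occurs only once, because $I_P(\Sigma^0)$ is a quotient of $I_{Q_1}(\varrho',\nu)$, which has the same character as the standard module. Finally, the leading coefficient of \eqref{eq:FE} is $\mathcal M_{P|\overline P}(0)\,\theta\,\Phi_0=(-1)^r\Phi_0\,\theta$.
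\end{proof}

\subsection{Factoring the twisted trace}
Write $T_v=\sum_{\Sigma_v}n(\Sigma_v)\Sigma_v$. Here the $\Sigma_v$ are distinct irreducible representations, each with a chosen action of $\theta$, and $n(\Sigma_v)\neq0$. Let $J^*_{P|\overline P}(\Sigma_v)$ be the leading Laurent coefficient at $s=0$ of the local intertwining operator $J_{P|\overline P}(\Sigma_v,s\omega)$. Put
\[
A'_v(f)=\sum_{\Sigma_v}n(\Sigma_v)\tr\big(J^*_{P|\overline P}(\Sigma_v)\,\theta f\mid I_P(\Sigma_v)\big).
\]

\begin{prop}\label{prop:factor}
A unique multiple $\wt A_v$ of $A'_v$ has leading term $\Pi_v^0$. It depends only on $\tau_v$, and
\[
\Tran S^G_c=\frac{\epsilon_\tau}2\bigotimes_v\wt A_v.
\]
\end{prop}
\begin{proof}
Take a test function that is spherical outside a large finite set $S$. The operator $\mathcal M_{P|\overline P}(s)$ respects the isotypic decomposition of $\cA_\tau(M_{\rm ad})$, and it acts trivially on the multiplicity spaces. So only $\theta$-invariant representations $\Sigma=\bigotimes'_v\Sigma_v$ contribute to \eqref{eq:E6}, each weighted by the trace of $\theta$ on its multiplicity space. By \eqref{eq:M} and Proposition \ref{prop:H}, this trace is $\prod_vn(\Sigma_v)$.

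For the representations that contribute, we have $\Sigma_v=\Sigma_v^0$ outside $S$, by the fundamental lemma. On vectors spherical outside $S$, we therefore have
\[
\mathcal M_{P|\overline P}(s)=r^S(s)\bigotimes_{v\in S}J_{P|\overline P}(\Sigma_v,s\omega),
\]
with a scalar $r^S(s)$ that does not depend on $\Sigma$. The left side is holomorphic and invertible at $s=0$. So its value there is the product of the leading Laurent coefficients on the right, and each $J^*_{P|\overline P}(\Sigma_v)$ is invertible. It follows that $A'_v$ is a twisted virtual character, and that $\Tran S^G_c$ is a multiple of $\bigotimes_{v\in S}A'_v$ at the places of $S$.

If $\Sigma_v\neq\Sigma_v^0$, all constituents of $I_P(\Sigma_v)$ have smaller Langlands exponent than $\Pi^0_v$. So do the constituents of $I_P(\Sigma_v^0)$ other than $\Pi^0_v$. By Proposition \ref{prop:sign}, the coefficient of $\Pi^0$ in $\Tran S^G_c$ is $\epsilon_\tau/2$. The result follows.
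\end{proof}

\subsection{Principal series}

\begin{lemma}\label{lem:PS}
If $\tau_v$ is not a discrete series, then $B_v$ is induced from a character of $L_0(F_v)$, and $\wt A_v=\Tran B_v$.
\end{lemma}
\begin{proof}
Let $\tau_v$ be induced from $\mu$. Composing $\mu$ with the cocharacter $2\nu$ gives characters $\chi$ of $L_0(F_v)$ and $\chi'$ of $L(F_v)$. The two factors of $\psi$ are exchanged by an element of $\wh H$, so Lemma \ref{lem:Sp8} shows that $\sigma_v$ is induced from $\chi$. Hence $B_v$ is induced from $\chi$; in particular, it is stable. Likewise, $T_v$ and $\Tran B_v$ are the twisted characters of $I^M_{Q\cap M}(\chi')$ and $I_Q(\chi')$.

Consider the intertwining operators between the representations induced from $\chi'e^{s\omega}$ along $Q$, $Q_1$, and $Q_2$. They are composites of rank one operators for the groups $L_\gamma$ in (R1). At $s=0$, the two inducing characters on $\GL_3\times\GL_2$ or $\GL_2\times\GL_1$ have exponents that differ by less than $\frac38$. So the induced representations of $L_\gamma(F_v)$ are irreducible, and all the leading coefficients $J^*$ are isomorphisms. They are therefore multiplicative up to scalars, and they remain the leading coefficients on every subquotient.

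Thus $A'_v$ is the twisted trace of $J^*_{Q_1|Q_2}\theta$ on $I_{Q_1}(\chi')$. Moreover, $J^*_{Q_1|Q_2}\,\theta\,J^*_{Q_1|Q}$ is a multiple of $J^*_{Q_1|Q}\,\theta$. So $A'_v$ is a multiple of the twisted character of $I_Q(\chi')$, and we finish by comparing leading terms.
\end{proof}

\section{From $\ty E_6$ to $\ty F_4$}\label{s:F4}

We now descend Proposition \ref{prop:factor} to $G$. This gives the multiplicity formula for virtual characters. Applying that formula to auxiliary cusp forms then shows that the local packets are true representations.

\subsection{The stable multiplicity formula}

\begin{theorem}\label{thm:stable}
There is a unique stable virtual character $A_v$ of $G(F_v)$ with transfer $\wt A_v$. Its leading term is $\pi_v^0$. We have $S^G_c=\frac{\epsilon_\tau}2\bigotimes_vA_v$, and
\begin{equation}\label{eq:virtual}
\cA_\tau(G)=\frac12\Big(\bigotimes_vB_v+\epsilon_\tau\bigotimes_vA_v\Big).
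\end{equation}
\end{theorem}
\begin{proof}
In Proposition \ref{prop:factor}, fix test functions away from $v$ at which the other factors are nonzero. We see that $\wt A_v$ is the transfer of a stable distribution. If $v$ is finite, we can take this distribution to be a virtual character, by \S\ref{ss:transfer}. If $v$ is archimedean, it is one by \eqref{eq:G}, once the infinitesimal character is fixed.

Transfer is injective on stable virtual characters and preserves the Langlands exponents of standard characters. So $A_v$ is unique and has leading term $\pi_v^0$. The difference $S^G_c-\frac{\epsilon_\tau}2\bigotimes_vA_v$ has transfer zero for each infinitesimal character. It vanishes by the surjectivity at finite places and the injectivity at archimedean places from \S\ref{ss:transfer}. Finally, \eqref{eq:virtual} follows from \eqref{eq:G} and Proposition \ref{prop:H}.
\end{proof}

\subsection{Local $A$-packets}\label{ss:local}
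Define
\[
\pi_v^\pm=\tfrac12(B_v\pm A_v).
\]
These virtual characters depend only on $\tau_v$. If $\tau_v$ is not a discrete series, Lemma \ref{lem:PS} gives $\pi_v^+=B_v$ and $\pi_v^-=0$. For the remaining places, we globalize.

\begin{lemma}\label{lem:globalize}
Let $\tau_v$ be a discrete series, let $F'$ be a number field with a place $v'$ such that $F'_{v'}\cong F_v$, and let $\epsilon=\pm1$. There is a non-dihedral cuspidal representation $\tau'$ of $\PGL_2(\A_{F'})$ with $\tau'_{v'}\cong\tau_v$ and $\epsilon_{\tau'}=\epsilon$.
\end{lemma}
\begin{proof}
By limit multiplicities \cite{Clo}, we can prescribe discrete series components at finitely many places. Take $\tau'_{v'}\cong\tau_v$. Take $\tau'$ to be Steinberg at a second place, so that it is not dihedral. At a third place $u$, of residue characteristic at least $5$, take $\tau'_u$ supercuspidal of conductor exponent $3$. Its parameter is induced from a character $\xi$ of a ramified quadratic extension. The parameter of $\Ad\tau'_u\times\tau'_u$ is then $\operatorname{Ind}\xi^3\oplus2\operatorname{Ind}\xi$, which has conductor exponent $9$.

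Let $\chi$ be a quadratic Hecke character that is unramified and nontrivial at $u$. We require it to be trivial at the archimedean places and at the other ramified places of $\tau'$, hence at $v'$. Twisting by $\chi$ multiplies the local root number of $\Ad\tau'\times\tau'$ by $(-1)^9$ at $u$, and by $\chi_w(-1)$ at every other place $w$. So $\epsilon_{\tau'\otimes\chi}=-\epsilon_{\tau'}$, and one of $\tau'$ and $\tau'\otimes\chi$ works.
\end{proof}

\begin{prop}\label{prop:genuine}
If $\tau_v$ is a discrete series, then $\pi_v^+$ and $\pi_v^-$ are finite sums of irreducible unitary representations.
\end{prop}
\begin{proof}
Take $\tau'$ as in Lemma \ref{lem:globalize}, and let $\pi$ be an irreducible representation of $G(F_v)$. The coefficient of $\pi_w^0$ in both $A_w$ and $B_w$ is $1$. So by \eqref{eq:virtual}, the coefficient of $\pi$ in $\pi_v^\epsilon$ is the multiplicity of $\pi\otimes\bigotimes'_{w\neq v'}\pi^0_w$ in $\cA_{\tau'}(G)$.
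\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Parts (1)--(3) follow from the definition of $\pi_v^\pm$, Theorem \ref{thm:stable}, and Lemma \ref{lem:PS}.

For (4), note that $\sigma_v$ is nonzero on some cuspidal test function. Indeed, if $\tau_v$ is supercuspidal, then $\sigma_v$ is Aubert dual to a discrete series. Otherwise we can use a matrix coefficient of the supercuspidal representation $\sigma_v^1$. Transfer identifies the cuspidal functions on $G(F_v)$ with the direct sum, over elliptic endoscopic data, of the stable cuspidal functions fixed by automorphisms of the datum \cite{A96}. The datum $H$ has no outer automorphisms. So there is a cuspidal $f$ with vanishing stable orbital integrals and $\sigma_v(f^H)\neq0$. Then $A_v(f)=0$ and $B_v(f)\neq0$, so $\pi_v^-\neq0$.

For (5), the infinitesimal character is regular when the weight $k$ satisfies $\frac{k-1}2>\frac32$, and $\sigma_v$ is the stable Adams--Johnson character of $H(\R)$. By \cite{AJ}, $B_v$ is the sum of the Adams--Johnson packet of $G(\R)$ with coefficients of absolute value $1$. By Proposition \ref{prop:genuine}, these coefficients are $1$, and $A_v$ is a signed sum of the same representations.

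Each member is attached to a real form $L_w$ of $L_0$. Let $q(L_w)$ be half the dimension of its symmetric space. On the elliptic set, the member equals $(-1)^{q(L_w)}$ times a sum of discrete series, and these sums partition the discrete $L$-packet. The member $\pi_v^0$ comes from the quasi-split form, with derived group $\SU(2,1)\times\SL_2(\R)$ and $q=3$. As $A_v$ is stable, it follows that
\begin{equation}\label{eq:elliptic}
A_v=-(\text{the stable discrete series character})\quad\text{on the elliptic set.}
\end{equation}
So $\pi_v^-$ consists of the members with $q(L_w)$ even. One of the $L_w$ is compact: declaring only the simple root outside $L_0$ to be noncompact gives $14$ noncompact positive roots, hence the split form. The corresponding member is a discrete series.
\end{proof}

\subsection{Arthur's multiplicity formula}\label{ss:AMF}

\begin{proof}[Proof of Theorem \ref{thmA}]
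Substitute $B_v=\pi_v^++\pi_v^-$ and $A_v=\pi_v^+-\pi_v^-$ in \eqref{eq:virtual} and expand. This gives the stated decomposition of $\cA_\tau(G)$.

Next, consider a residual summand. Its cuspidal support $\rho\otimes e^\lambda$ lies on a proper Levi subgroup $L'$ of $G$. Suppose that $\wh L'$ lies in the Levi subgroup of type $\ty B_3$, which is contained in $\wh H$. By \cite{A13}, the standard representation of $\wh H$ then gives an isobaric representation of $\GL_9$ with a character among its constituents. Lemma \ref{lem:M} says that it is $\Ad\tau[3]$, a contradiction. Suppose instead that $\wh L'$ lies in the Levi subgroup $\mathrm{GSp}_6$ of type $\ty C_3$. By \cite{CFK} for $\GSpin_7$, the eigensystem $c$ then comes from the Levi subgroup of $G'$ of type $\ty A_5$. This contains no conjugate of $L$ or $M$, contrary to Lemma \ref{lem:support}.

Every other Levi subgroup has type $\ty A_2+\ty A_1$. So the exponents of $\rho$ are approximately $0$, and up to conjugacy $\lambda=\nu$ and $L'=L_0$. The group $\wh L_0$ acts faithfully on $V(\frac32)\oplus V(1)$, so Lemma \ref{lem:density}.(1) gives $\rho=\varrho$. The numerator in the constant term of its Eisenstein series is
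\[
L(s,\Ad\tau\times\tau)\,L(2s,\Ad\tau\times\Ad\tau)\,L(3s,\tau)\,L(4s,\Ad\tau),
\]
and $\nu$ corresponds to $s=\frac12$. At that point the denominator is finite and nonzero, and the local integrals converge, with images $\pi_v^0$. So there is a pole exactly when $L(\frac12,\Ad\tau\times\tau)=L(\frac12,\tau)L(\frac12,\Sym^3\tau)$ is nonzero, and then the residue is $\bigotimes'_v\pi_v^0$.
\end{proof}

\subsection{Definite forms}\label{ss:definite}

\begin{proof}[Proof of Theorem \ref{thmC}]
The group $G^c$ is a pure inner form of $G$ that is split at every finite place. Its stable trace formula involves the same distributions $S^G_c$ and $S^H_c$, and the normalized local transfer factors satisfy the product formula \cite{Kal}. So \eqref{eq:virtual} holds for $G^c$, after we replace $A_v$ and $B_v$ at the real places by the transfers $A_v^c$ of $A_v$ and $B_v^c$ of $\sigma_v$.

These transfers depend only on the elliptic set. There $A_v$ is given by \eqref{eq:elliptic}, and $\sigma_v$ is a stable discrete series character up to sign. Shelstad's character identities \cite{She} give $A_v^c=-W_v$ and $B_v^c=b_vW_v$ with $b_v=\pm1$. To find $b_v$, apply Lemma \ref{lem:globalize} with $F'=\Q$ and $\epsilon=+1$. The multiplicity of $W_v\otimes\bigotimes'_{p}\pi_p^0$ on the definite form over $\Q$ is then $\frac12(b_v-1)$, so $b_v=1$. Therefore
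\[
\cA_\tau(G^c)=W\otimes\frac12\Big(\bigotimes_{v<\infty}B_v+(-1)^d\epsilon_\tau\bigotimes_{v<\infty}A_v\Big),
\]
and we expand as before.
\end{proof}

\end{document}
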